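\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{introthm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\zz}{{\mathbb Z}}
\newcommand{\qq}{{\mathbb Q}}
\newcommand{\rr}{{\mathbb R}}
\newcommand{\cc}{{\mathbb C}}
\newcommand{\pp}{{\mathbb P}}
\newcommand{\oo}{{\mathcal O}}
\newcommand{\Sym}{\operatorname{Sym}}

\begin{document}
\title[Calabi--Yau varieties of Picard rank one]
{On the rational points of Calabi--Yau varieties of Picard rank one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct, in every dimension $n\geq 3$, a smooth Calabi--Yau
complete intersection in projective space whose points over $\qq$
are Zariski-dense. It is cut out by $n+1$ quadrics in $\pp^{2n+1}$,
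it has Picard rank one and it is dominated by a hyperelliptic Jacobian.
We also exhibit a complete deformation family of Calabi--Yau
threefolds of Picard rank one in which the members with potentially
dense rational points are dense for the Euclidean topology.
\end{abstract}
\maketitle

\section*{Introduction}
Fix a number field $K$, an integer $n\geq 2$ and a monic separable
polynomial $h\in K[t]$ of degree $2n+1$. For an element $\xi$ of the
algebra $A=K[t]/(h)$ write $\xi^2=\sum_{j=0}^{2n}q_j(\xi)\,t^j$, so that
the $q_j$ are quadratic forms on $A$. The system
\begin{equation}\label{quad}
 q_n(\xi)=(-1)^nz^2,
 \qquad
 q_j(\xi)=0\quad\text{for } j\in\{n+1,\dots,2n\}
\end{equation}
defines a subscheme $X_h$ of $\pp(A\oplus K)=\pp^{2n+1}$.
When $h$ splits and $n$ is even, the solutions of~\eqref{quad} with
$z=1$ describe the monic polynomials of degree $n$ which take square
values at the roots of $h$.

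For $n\geq 3$ the scheme $X_h$ is a \emph{Calabi--Yau variety}: it is
smooth, projective and geometrically simply connected, its canonical
class is trivial and it has no non-zero regular $i$-forms for
$0<i<n$. Campana's conjecture~\cite{Ca} predicts that the rational
points of such a variety are \emph{potentially dense}, that is,
Zariski-dense over some finite extension of the ground field.

The problem of finding Calabi--Yau threefolds with dense rational
points was raised by Yu.~Tschinkel in~\cite[after Problem~3.5]{Ts}.
F.~Bogomolov, L.~H.~Halle, F.~Pazuki and S.~Tanimoto~\cite{BHPT} found
examples fibered in abelian surfaces, and F.~Suzuki~\cite{Su} found
elliptically fibered examples over $\qq$ in all dimensions. As with
the elliptic K3 surfaces of~\cite{BT2}, the fibration is essential to
the proof, and it forces the (geometric) Picard rank to be at least
two. For hyperk\"ahler varieties more is known: E.~Amerik and
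C.~Voisin~\cite{AV} used a rational self-map to treat certain
fourfolds of Picard rank one, and T.~Gong~\cite{Go} has recently treated
Lagrangian fibrations of the known deformation types. Over complex
function fields there are Calabi--Yau hypersurfaces with dense rational
points~\cite{HT2}. Over number fields, to our knowledge, potential
density was not known for any Calabi--Yau threefold of Picard rank
one, nor for any smooth Calabi--Yau complete intersection of dimension
at least three in projective space.

In this paper we show that such varieties exist, already over $\qq$.

\begin{introthm}\label{main1}
Let $n\geq 3$. The complete intersection $X_h$ is a Calabi--Yau variety
of dimension $n$ and Picard rank one, and its rational points are
potentially dense. The set $X_h(K)$ itself is Zariski-dense in each
of the following cases:
\begin{enumerate}
\item\label{even} $n$ is even, while $K$ and $h$ are arbitrary;
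\item\label{tri} $n$ is arbitrary, $K=\qq$ and $h=t^{2n+1}-4t+1$.
\end{enumerate}
\end{introthm}

The varieties $X_h$ are special in their deformation family. Our second
result shows that, in Picard rank one, potential density need not be
confined to a proper closed subset of the moduli space. Let
$V\subset\pp^6$ be the quintic del Pezzo threefold and let $W$ be the
vector space of quartic forms on $\pp^6$. For $b\in W$ denote by $X_b$ the
double cover of $V$ with equation $z^2=b$.

\begin{introthm}\label{main2}
The smooth double covers $X_b$ are Calabi--Yau threefolds of Picard
rank one, and they form a complete deformation family with $101$ moduli.
The set of $b\in W(\overline\qq)$ such that $X_b$ is smooth and has
potentially dense rational points is dense in $W(\cc)$ for the
Euclidean topology. It contains elements $b\in W(\qq)$ such that
$X_b(\qq)$ is Zariski-dense.
\end{introthm}

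Theorem~\ref{main1} rests on the fact that $X_h$ is dominated by the
Jacobian of the curve $y^2=h(t)$. For $n=2$ this is classical, since
$X_h$ is then Klein's model of a Kummer surface; the density of its
rational points was studied in~\cite{ALT} for curves with an extra
involution. For larger $n$ these varieties go back to
T.~Terasoma~\cite{Te}, and it is known that their singular quotient by the
even sign changes of the coordinates is dominated by the
Jacobian~\cite[\S 2]{GSSZ}. We lift this map to $X_h$ by
composing it with multiplication by two.
For Theorem~\ref{main2} we follow the strategy applied to quartic
threefolds by J.~Harris and Yu.~Tschinkel~\cite{HaT}. The curves of genus
one lying over the lines of $V$ cover $X_b$, although they are not the
fibers of a fibration, and their family has an elliptic surface as a
multisection. A Noether--Lefschetz argument then provides this surface
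with a section for a dense set of parameters.
We do not prove potential density for every $X_b$, and we have no
result for quintic threefolds in $\pp^4$.

Section~\ref{se-quad} contains the geometry of $X_h$ and the
construction of the map from the Jacobian. In Section~\ref{se-rat} we
deduce Theorem~\ref{main1} and write down explicit equations.
Section~\ref{se-double} introduces the threefolds $X_b$ and reduces
the density of their rational points to the existence of a section of
an elliptic surface. Such sections are produced in Section~\ref{se-nl},
where we prove Theorem~\ref{main2}.

\section{Intersections of quadrics}\label{se-quad}
Throughout this section $n\geq 2$. We identify $\pp^n=\Sym^n\pp^1$ with the
projective space of polynomials in $t$ of degree at most $n$.
By~\eqref{quad} there is a morphism
\[
 \pi\colon X_h\to\pp^n
 \qquad
 [\xi,z]\mapsto\Big[\sum_{j=0}^n q_j(\xi)\,t^j\Big].
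\]

\subsection{Smoothness}
\begin{lemma}\label{smooth}
The scheme $X_h$ is a smooth and geometrically irreducible complete
intersection of dimension $n$, and $\pi$ is finite of degree $2^{2n+1}$.
If $n\geq 3$, then $X_h$ is a Calabi--Yau variety of Picard rank one.
\end{lemma}

\begin{proof}
We work over $\cc$. Let $a_1,\dots,a_{2n+1}$ be the roots of $h$ and take
$y_0=z$ and $y_i=\xi(a_i)$ as coordinates. For a polynomial $f$ of
degree at most $n$ let $\ell_0(f)$ be $(-1)^n$ times its coefficient of
$t^n$, and let $\ell_i(f)=f(a_i)$ for $i\geq 1$. Any $n+1$ of the forms
$\ell_0,\dots,\ell_{2n+1}$ are linearly independent, since a non-zero $f$
has at most $n$ roots, and at most $n-1$ if $\ell_0(f)=0$. Hence the image
$\Lambda\subset\cc^{2n+2}$ of $(\ell_0,\dots,\ell_{2n+1})$ has dimension
$n+1$, and a non-zero vector of $\Lambda$ has at most $n$ vanishing
coordinates.

The polynomial $\sum_{j\leq 2n} q_j(\xi)t^j$ takes the value $y_i^2$ at $a_i$.
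Thus the equations~\eqref{quad} are linear in the $y_i^2$, and they say
that $(y_0^2,\dots,y_{2n+1}^2)$ lies in $\Lambda$. In other words $X_h$ is
the inverse image of $\pp(\Lambda)\cong\pp^n$ under the map which squares
the coordinates. This gives the dimension of $X_h$ and the assertion
about $\pi$.

If the Jacobian matrix had rank less than $n+1$ at a point $y\in X_h$,
there would be a non-trivial relation $\sum c_i\ell_i=0$ with
$c_iy_i=0$ for all $i$. It would involve at most $n$ of the
$\ell_i$, which is impossible. Therefore $X_h$ is smooth, and it is
connected, being a complete intersection of positive dimension.
Its canonical class is trivial by adjunction, and the remaining
assertions follow from the Lefschetz hyperplane theorem.
\end{proof}

\subsection{The Jacobian}
Let $C$ be the smooth projective curve of genus $n$ with affine equation
$y^2=h(t)$. We denote by $\infty$ its point at infinity, by $\iota$ the
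hyperelliptic involution and by $J$ the Jacobian of $C$. The
identity~\eqref{norm} below is the one which underlies $2$-descent on $J$
(see~\cite{Sc}, and~\cite[Chapter~IIIa]{Mum} for the description of
divisors by polynomials).

\begin{theorem}\label{dom}
There is a dominant rational map $\Phi\colon J\dashrightarrow X_h$ defined
over $K$. If $n$ is even, then $\Phi\circ[-1]=\Phi$.
\end{theorem}

\begin{proof}
Let $L=K(J)$ and let $D\in J(L)$ be the generic point. The map
$\Sym^nC\to J$ given by $E\mapsto[E-n\infty]$ is birational and
multiplication by two is surjective. Hence there are unique
effective divisors $E$ and $E'$ of degree $n$ on $C_L$ such that
\[
 D=[E-n\infty]
 \qquad\text{and}\qquad
 2D=[E'-n\infty],
\]
and neither of them contains a Weierstrass point. Let $u,u'\in L[t]$ be
the monic polynomials of degree $n$ whose roots are the
$t$-coordinates of the points of $E$ and $E'$ respectively. Both are
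coprime to $h$.

The divisor $2E+\iota E'-3n\infty$ is principal. It is therefore the
divisor of a function $g=p+qy$ with $p,q\in L[t]$. The order of the pole at
$\infty$ is even for $p$ and odd for $qy$, and the larger of the two
orders is $3n$. Thus $\deg p^2=3n>\deg q^2h$ if $n$ is even, while
$\deg q^2h=3n>\deg p^2$ if $n$ is odd. We rescale $g$ so that $p$ is
monic in the first case and $q$ is monic in the second. Comparing
divisors and leading coefficients we find
\begin{equation}\label{norm}
 g\cdot\iota^*g=p^2-q^2h=(-1)^nu^2u'.
\end{equation}
The element $\xi=p/u$ of $A\otimes_KL$ satisfies $\xi^2=(-1)^nu'$, so that
$[\xi,1]$ is a point of $X_h(L)$. This point defines $\Phi$.

The map $\pi\circ\Phi$ sends $D$ to $[u']$, hence it is the composition
\[
 J\xrightarrow{\ [2]\ }J\dashrightarrow\Sym^nC\longrightarrow\Sym^n\pp^1 .
\]
This is dominant, so the image of $\Phi$ has dimension $n$ and $\Phi$ is
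dominant by Lemma~\ref{smooth}. Finally, replacing $D$ by $-D$ replaces
$E$ and $E'$ by $\iota E$ and $\iota E'$, which does not affect $u$. If $n$
is even, the normalized function $g$ is replaced by $p-qy$, and $\xi$ is
unchanged.
\end{proof}

\begin{remark}
The composition $\pi\circ\Phi$ has degree $2^{3n}$, so that $\Phi$ has degree
$2^{n-1}$. For $n=2$ we recover the birational map between
$J/\langle-1\rangle$ and the K3 surface $X_h$.
\end{remark}

\section{Rational points}\label{se-rat}
In even dimension the symmetry of $\Phi$ produces rational curves, and no
information on the group $J(K)$ is needed. In odd dimension we use a
Jacobian with dense rational points.

\begin{lemma}\label{curves}
If $n$ is even, the images of the morphisms $\pp^1\to X_h$ defined
over $K$ have Zariski-dense union.
\end{lemma}

\begin{proof}
For $k\geq 1$ let $j_k\colon C\to J$ be the morphism $P\mapsto k[P-\infty]$.
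The abelian variety $J_\cc$ has countably many proper algebraic
subgroups. Each of them meets the irreducible curve $j_1(C)$ in a finite
set, because this curve generates $J$. Hence there is a point
$P\in C(\cc)$ such that the points $j_k(P)$ are Zariski-dense, and in
particular $\bigcup_kj_k(C)$ is dense in $J$.

Let $J^\circ$ be the domain of definition of $\Phi$. The sets
$\Phi(j_k(C)\cap J^\circ)$ have dense union in $X_h$. If $j_k(C)$ meets
$J^\circ$, then $\Phi\circ j_k$ extends to a morphism $C\to X_h$ defined over
$K$. Since $j_k\circ\iota=-j_k$, Theorem~\ref{dom} shows that this morphism
factors through $C/\langle\iota\rangle=\pp^1$.
\end{proof}

\begin{lemma}\label{trinomial}
Let $m=2n+1\geq 5$ and $h=t^m-4t+1$. Then $h$ is separable and $J(\qq)$ is
Zariski-dense in $J$.
\end{lemma}

\begin{proof}
By Rouch\'e's theorem $h$ has no root on the unit circle and exactly one
root inside it. A non-constant monic factor of $h$ in $\zz[t]$ has constant
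term $\pm1$, so it has a root inside the circle. Thus $h$ is irreducible.

We compute the Galois group of $h$ as in~\cite{Os}. The polynomial
\[
 th'-mh=4(m-1)t-m
\]
has coprime coefficients. Hence, modulo any prime, the greatest common
divisor of $h$ and $h'$ has degree at most one, and at most two roots of
$h$ come together. Every inertia group is therefore trivial or
generated by a transposition. The inertia groups generate the Galois
group by Minkowski's theorem, and a transitive subgroup of $S_m$
generated by transpositions is $S_m$. Now Zarhin's
theorem~\cite[Theorem~2.1]{Za} states that, in characteristic zero, the
Jacobian of $y^2=h(t)$ has geometric endomorphism ring $\zz$ when $h$ has
degree $m\geq 5$ and Galois group $S_m$ or $A_m$. Thus $J$ is geometrically
simple, and it suffices to find a point of infinite order in $J(\qq)$.

Let $D=[(0,1)-\infty]$. The points of order two of $J$ correspond to the
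non-empty sets of roots of $h$ of even cardinality, so none of them is
rational. If $D$ were torsion, it would have odd order and it would lie in
$2J(\qq)$. The descent homomorphism $J(\qq)\to A^*/A^{*2}$ of~\cite{Sc} sends
$[(t_0,y_0)-\infty]$ to $t_0-t$ when $y_0\neq0$, so $-t$ would be a square in
$A$. This is false: since $h(0)=1$ and $h(1)=-2$, the field $A$ has a real
embedding in which $t$ is positive.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main1}]
The geometric assertions are in Lemma~\ref{smooth}. The rational points
of an abelian variety over a number field are potentially
dense~\cite[Proposition~3.1]{HT1}, hence so are those of $X_h$ by
Theorem~\ref{dom}. Case~\eqref{even} follows from Lemma~\ref{curves}, and
case~\eqref{tri} from Theorem~\ref{dom} and Lemma~\ref{trinomial}.
\end{proof}

\begin{example}
Take $h=t^7-4t+1$, write $\xi=x_0+x_1t+\dots+x_6t^6$ and put
$c_k=\sum_{i+j=k}x_ix_j$. The system~\eqref{quad} becomes
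\[
 X_h\colon\quad
 \left\{
 \begin{array}{rcl}
  c_3+4c_9-c_{10}+z^2 & = & 0\\[2pt]
  c_4+4c_{10}-c_{11} & = & 0\\[2pt]
  c_5+4c_{11}-c_{12} & = & 0\\[2pt]
  c_6+4c_{12} & = & 0.
 \end{array}
 \right.
\]
This is a smooth Calabi--Yau threefold in $\pp^7$ with $X_h(\qq)$
Zariski-dense. One of its points is
$[x_0,\dots,x_6,z]=[6,-4,0,0,0,-1,-2,1]$.
\end{example}

\begin{example}
Let $n$ be even and let $a_1,\dots,a_{2n+1}$ be distinct rational numbers.
Applying Lemma~\ref{curves} to $h=\prod(t-a_i)$, we find that the monic
polynomials $f\in\qq[t]$ of degree $n$ such that all the $f(a_i)$ are squares
are Zariski-dense in the space of monic polynomials of degree $n$.
\end{example}

\section{Double covers of the del Pezzo threefold}\label{se-double}
We identify $\pp^6$ with the projective space of binary sextics in $x,y$.
Following Mukai and Umemura~\cite[\S 3]{MU}, we define $V$ over $\qq$ as the
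closure of the $\operatorname{PGL}_2$-orbit of $xy(x^4-y^4)$. It is a smooth,
projectively normal Fano threefold of degree five, with
\[
 \omega_V=\oo_V(-2),\quad b_2(V)=1,\quad h^{2,1}(V)=0,\quad
 h^0(T_V)=3,\quad h^1(T_V)=0
\]
(see~\cite{MU,IP}). If $u$ and $v$ are independent linear forms, the line
\begin{equation}\label{line}
 \bigl\{\,[uv(\alpha u^4+\beta v^4)] : [\alpha,\beta]\in\pp^1\bigr\}
\end{equation}
is contained in $V$, and these lines cover the open orbit. For $b\in W$ the
threefold $X_b\subset\pp(1^7,2)$ is smooth exactly when
$B=V\cap\{b=0\}$ is a smooth surface.

\subsection{Topology and deformations}
\begin{proposition}\label{family}
If $X_b$ is smooth, then it is a Calabi--Yau threefold of Picard rank one.
The Kodaira--Spencer map $W\to H^1(T_{X_b})$ is surjective, and
$h^1(T_{X_b})=101$.
\end{proposition}

\begin{proof}
Write $X=X_b$ and let $\varphi\colon X\to V$ be the covering map. We have
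$\omega_X=\varphi^*\omega_V(2)=\oo_X$ and
$\varphi_*\oo_X=\oo_V\oplus\omega_V$, so that $H^1(\oo_X)=H^2(\oo_X)=0$.
The surface $B$ is a smooth ample divisor both in $V$ and, as the
ramification locus, in $X$. By the Lefschetz theorem
$\pi_1(X)\cong\pi_1(B)\cong\pi_1(V)$, which is trivial, and
$H^2(X,\qq)$ injects into $H^2(B,\qq)$. The covering involution fixes $B$
pointwise, so it acts trivially on $H^2(X,\qq)$. This gives
$b_2(X)=b_2(V)=1$.

The eigenspace decomposition for the involution is
\[
 \varphi_*T_X=T_V(-\log B)\oplus T_V(-2).
\]
The second summand is isomorphic to $\Omega^2_V$, which has no first
cohomology. The sequence $0\to T_V(-\log B)\to T_V\to\oo_B(4)\to0$ then yields
the exact sequence
\[
 0\to H^0(T_V)\to H^0(\oo_B(4))\to H^1(T_X)\to 0,
\]
where we used $H^0(T_X)\cong H^0(\Omega^2_X)=0$ and $H^1(T_V)=0$. The
Kodaira--Spencer map is the composition of the surjective restriction
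$W\to H^0(\oo_B(4))$ with the last map. By Riemann--Roch
$h^0(\oo_V(4))=105$, hence $h^1(T_X)=104-3=101$.
\end{proof}

\subsection{Elliptic fibrations}
For $b\in W$ and linear forms $u,v$ we put
\[
 R_b(u,v)=b(u^5v)
 \qquad\text{and}\qquad
 Q_b(u,v;\alpha,\beta)=b\bigl(uv(\alpha u^4+\beta v^4)\bigr).
\]
The form $R_b$ has bidegree $(20,4)$ on $\pp^1\times\pp^1$, while $Q_b$ is a
binary quartic in $\alpha,\beta$ whose value at $(1,0)$ is $R_b$. We write
$R_b(s,t)$ and $Q_b(s,t)$ when $u=x+sy$ and $v=x+ty$. Let $U\subset W$ be the set
of the forms $b$ such that
\begin{enumerate}
\item[(a)] the threefold $X_b$ is smooth;
\item[(b)] the equation $R_b=0$ defines a smooth curve in $\pp^1\times\pp^1$;
\item[(c)] at some geometric point $(s,t)$ of the affine curve $R_b(s,t)=0$ the
quartic $Q_b(s,t)$ has four distinct roots.
\end{enumerate}
The family of curves $R_b=0$ is flat over the locus where $R_b$ is not
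identically zero, so condition (c) is open on that locus. Hence $U$ is a
Zariski open subset defined over $\qq$; it is non-empty by
Lemma~\ref{seed} below.

For $b\in U$ let $S_b$ be the double cover of $\pp^1\times\pp^1$ with equation
$w^2=R_b(u,v)$, and let $f\colon S_b\to\pp^1$ be the projection to $u$. The
surface $S_b$ is smooth and the generic fiber of $f$ has genus one. The
direct image of $\oo_{S_b}$ on $\pp^1\times\pp^1$ is
$\oo\oplus\oo(-10,-2)$, so that
\begin{equation}\label{inv}
 \omega_{S_b}=f^*\oo(8),\qquad h^1(\oo_{S_b})=0,\qquad h^2(\oo_{S_b})=9.
\end{equation}
In particular $f$ is relatively minimal.

\begin{theorem}\label{criterion}
Let $K$ be a number field and $b\in U(K)$. If $f\colon S_b\to\pp^1$ has a section
defined over $K$, then $X_b(K)$ is Zariski-dense.
\end{theorem}

The proof consists of two applications of the following standard lemma.
It is a form of the criterion of Bogomolov and Tschinkel~\cite{BT1}; the
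formulation with two intersecting sections is the one used
in~\cite[\S 3.3]{ALT}.

\begin{lemma}\label{two}
Let $T$ be a smooth geometrically irreducible variety over $K$ such that
$T(K)$ is Zariski-dense. Let $Y\to T$ be either a smooth proper family of
curves of genus one, or a smooth relatively minimal elliptic surface.
If it has two distinct sections over $K$ which meet at a geometric point,
then $Y(K)$ is Zariski-dense.
\end{lemma}

\begin{proof}
In both cases the smooth locus of $Y\to T$ contains all the sections, and it
is a separated commutative group scheme over $T$ with the first section as
its zero. For $N\geq1$ the kernel of multiplication by $N$ is \'etale and
separated over $T$, so that two of its sections which meet are equal. Hence
the second section has infinite order. Its multiples are infinitely many
distinct prime divisors of $Y$, each isomorphic to $T$ over $K$.
\end{proof}

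\begin{proof}[Proof of Theorem~\ref{criterion}]
Write the section as $u\mapsto(u,v(u),w(u))$, where $v\colon\pp^1\to\pp^1$ has
degree $d\geq0$ and $w$ is a binary form of degree $10+2d$. The branch curve
is smooth and ample, hence irreducible, and it has degree four over the
first factor. It does not contain the graph of $v$, so $w\neq0$. The two
sections $(u,v(u),\pm w(u))$ are thus distinct, and they meet over the zeros
of $w$. By Lemma~\ref{two} the set $S_b(K)$ is Zariski-dense.

Let $T\subset S_b$ be the open subset of the affine surface $w^2=R_b(s,t)$ where
$Q_b(s,t)$ has four distinct roots, and let $Y\subset T\times\pp(1,1,2)$ be
defined by
\[
 z^2=Q_b(s,t;\alpha,\beta).
\]
This is a smooth proper family of curves of genus one over $T$. It has the
two distinct sections $[\alpha,\beta,z]=[1,0,\pm w]$, which meet by
condition~(c). By Lemma~\ref{two} the set $Y(K)$ is Zariski-dense. Finally,
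consider the morphism
\[
 Y\to X_b
 \qquad
 (s,t,w,[\alpha,\beta,z])\mapsto[uv(\alpha u^4+\beta v^4),z].
\]
Its composition with $X_b\to V$ is dominant, because the lines~\eqref{line}
cover the open orbit. Since $X_b$ is irreducible, $Y$ dominates $X_b$.
\end{proof}

\section{Noether--Lefschetz loci}\label{se-nl}
It remains to find parameters to which Theorem~\ref{criterion} applies.

\begin{theorem}\label{nl}
The set of $b\in U(\overline\qq)$ such that $f\colon S_b\to\pp^1$ has a section
over $\overline\qq$ is dense in $W(\cc)$ for the Euclidean topology.
\end{theorem}

We first construct one surface with a section, and we show that
preserving this section imposes the largest possible number of conditions
on $b$. The theorem then follows by M.~Green's density argument
(see~\cite[\S 5]{CHM} and~\cite[\S 5.3.4]{Vo}), in which we keep track of a
parity condition.

\subsection{A surface with a section}
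The sextics $u^5y$ form a rational normal quintic curve $\Gamma$ in the
hyperplane of the multiples of $y$. Hence the restriction map
\[
 \rho\colon W\to H^0(\pp^1,\oo(20))
 \qquad
 b\mapsto R_b(u,y)
\]
is surjective, and the common zero locus of its kernel is $\Gamma$. Let $r(u)$
be the tenth power of the coefficient of $y$ in $u$.

\begin{lemma}\label{seed}
There is a form $b_0\in U(\qq)$ with $\rho(b_0)=r^2$. In particular
$S_{b_0}$ has the section $\sigma\colon u\mapsto(u,y,r(u))$, defined over $\qq$.
\end{lemma}

\begin{proof}
Let $W_0\subset W$ be the inverse image of the line spanned by $r^2$. Since $U$
is open and invariant under scaling, it suffices to show that each of
(a), (b) and (c) holds for a general element of $W_0$.

The only base point of $W_0$ in $\pp^6$ is $x^5y$, and the only base point of
the forms $R_b$ with $b\in W_0$ is $(u,v)=(x,y)$. By Bertini's theorem we need
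to check (a) and (b) only at these points. Let $e_0$ and $e_1$ be the
coefficients of $x^6$ and $x^5y$ in a sextic. The quartic $e_0e_1^3$ lies in
$\ker\rho$, and its value at the point $x^5(y+\mu x)$ of $V$ is $\mu$. Thus for
a general $b\in W_0$ the function $\mu\mapsto b(x^5(y+\mu x))$ has non-zero
derivative at $0$. This proves (a) and (b).

Now fix $s\neq t$ and let $\ell$ be the line~\eqref{line} with $u=x+sy$ and
$v=x+ty$. The form $e_0$ restricts to $\alpha+\beta$ on $\ell$, so every quartic
on $\ell$ divisible by $\alpha+\beta$ is the restriction of an element of
$\ker\rho$. The point of $\ell$ with $\alpha+\beta=0$ is a sextic with distinct
roots, hence it is not on $\Gamma$ and some element of $\ker\rho$ does not
vanish there. It follows that $\ker\rho$ surjects onto the space of quartics on
$\ell$. We can therefore choose $b$ with $\rho(b)=r^2$ such that $Q_b(s,t)$ has
four distinct roots, one of which is $[1,0]$. This $b$ satisfies (c), and
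$R_b$ is not identically zero. By openness, (c) holds for a general element
of $W_0$.
\end{proof}

\subsection{Deformations of the section}
We now work over $\cc$. The surfaces $S_b$ form a smooth projective family
over $U$, with Kodaira--Spencer maps $\kappa_b\colon W\to H^1(T_{S_b})$. For a
class $\lambda\in H^1(\Omega^1_{S_b})$, cup product and contraction give a linear
map
\[
 \delta_{b,\lambda}\colon W\to H^2(\oo_{S_b})
 \qquad
 b'\mapsto\kappa_b(b')\cup\lambda .
\]

\begin{lemma}\label{surj}
The map $\delta_{b_0,[\sigma]}$ is surjective.
\end{lemma}

\begin{proof}
Write $S=S_{b_0}$ and identify $\sigma$ with its image. The connecting map
$H^1(\oo_\sigma(\sigma))\to H^2(\oo_S)$ of the sequence
\[
 0\to\oo_S\to\oo_S(\sigma)\to\oo_\sigma(\sigma)\to0
\]
is Serre dual to the restriction $H^0(\omega_S)\to H^0(\omega_S|_\sigma)$, which
is bijective by~\eqref{inv}. Since $H^1(\oo_S)=0$, we get
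$H^1(\oo_S(\sigma))=0$.

Let $b'$ be in the kernel of $\delta_{b_0,[\sigma]}$, and let $S_\varepsilon$ be
the surface associated to $b_0+\varepsilon b'$ over
$\cc[\varepsilon]/(\varepsilon^2)$. The class $\delta_{b_0,[\sigma]}(b')$ is the
obstruction to extending $\oo_S(\sigma)$ to
$S_\varepsilon$~\cite[Theorem~3.3.11]{Se}. Thus the line bundle extends, and so
do its global sections, by the vanishing just proved. We obtain a flat
deformation of the curve $\sigma$ in $S_\varepsilon$. Its projection to the
base of the fibration is an isomorphism, since this holds modulo
$\varepsilon$. It is therefore a section, of the form
\[
 v=y+\varepsilon\mu x,\qquad w=r+\varepsilon r_1,
\]
with $\mu\in H^0(\pp^1,\oo)=\cc$ and $r_1\in H^0(\pp^1,\oo(10))$. The coefficient
of $\varepsilon$ in the equation of $S_\varepsilon$ gives
\[
 \rho(b')=2rr_1-\mu\,\frac{d}{d\tau}\Big|_{\tau=0}R_{b_0}(u,y+\tau x).
\]
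Hence $\rho(b')$ lies in a fixed subspace of dimension at most $11+1=12$ of
the $21$-dimensional space $H^0(\pp^1,\oo(20))$. As $\rho$ is surjective, the
kernel of $\delta_{b_0,[\sigma]}$ has codimension at least nine. This is the
dimension of $H^2(\oo_S)$ by~\eqref{inv}.
\end{proof}

\subsection{Density}
\begin{proof}[Proof of Theorem~\ref{nl}]
The set $U(\cc)$ is connected and dense in $W(\cc)$ by Lemma~\ref{seed}. Let
$\mathcal H\to U(\cc)$ be the real analytic vector bundle whose fiber over $b$
is $H^{1,1}(S_b)\cap H^2(S_b,\rr)$. The pairs $(b,\lambda)$ such that
$\delta_{b,\lambda}$ is not surjective form a closed real analytic subset of the
connected manifold $\mathcal H$. This subset is proper by Lemma~\ref{surj},
hence it is nowhere dense.

Let $\Omega\subset U(\cc)$ be an open ball. Parallel transport identifies the
groups $H^2(S_b,\zz)/\text{torsion}$, for $b\in\Omega$, with a single lattice
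$H$, and it defines a map
\[
 \psi\colon\mathcal H|_\Omega\to H\otimes\rr
\]
which is the inclusion on each fiber. The quotient of $H\otimes\rr$ by the
fiber $\mathcal H_b$ is isomorphic to $H^2(\oo_{S_b})$ as a real vector space. By
Griffiths' description of the differential of the period map, the
differential of $\psi$ at $(b,\lambda)$ induces $\pm\delta_{b,\lambda}$ from $W$ to
this quotient~\cite[\S 5.3.4]{Vo}. Thus $\psi$ is a submersion at some point.
Its image is stable under multiplication by positive real numbers, so it
contains arbitrarily large balls and meets every coset of $2H$ in $H$.

The class $F$ of a fiber of $f$ is flat over $U(\cc)$. Transporting $[\sigma]$
along a path from $b_0$, we obtain a class in $H$ whose product with $F$ is
one. Considering its coset, we find a point $b\in\Omega$ and an integral class
of type $(1,1)$ on $S_b$ whose product with $F$ is odd. By the Lefschetz
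theorem on $(1,1)$-classes, the generic fiber of $f$ has a divisor of odd
degree. It also has one of degree two, being a double cover of $\pp^1$. It
therefore has a divisor of degree one, and a rational point by
Riemann--Roch. Thus $f\colon S_b\to\pp^1$ has a section.

Let $d$ be the degree of the map $v(u)$ associated to this section. The
sections of degree $d$ of the surfaces in our family are parametrized by a
scheme $M$ of finite type over $\qq$, whose points are the forms $b\in U$
together with the coefficients of $v(u)$ and $w(u)$. The inverse image of
$\Omega$ in $M(\cc)$ is open and non-empty, and $M(\overline\qq)$ is dense in
$M(\cc)$ for the Euclidean topology. Hence we can choose both $b\in\Omega$ and
the section to be defined over $\overline\qq$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
The first assertion follows from Proposition~\ref{family}, since a family with
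surjective Kodaira--Spencer map is complete. If $b$ is one of the parameters
given by Theorem~\ref{nl}, then $b$ and a section of $S_b$ are defined over a
number field $K$, and $X_b(K)$ is Zariski-dense by Theorem~\ref{criterion}. For
the form $b_0$ of Lemma~\ref{seed} we can take $K=\qq$.
\end{proof}

\end{document}
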